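\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\db}{\bar\partial}
\newcommand{\bw}{\mathbf w}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Intersections in arbitrary dimension and codimension]{Intersection of almost complex submanifolds in arbitrary dimension and codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the preimage of an almost complex submanifold under a pseudoholomorphic map has a locally finite partition into almost complex submanifolds, with no restriction on dimension or codimension. Each of these has locally finite volume, has a frontier of real codimension at least two, and defines a closed current. This extends a theorem of Zhang, in which the domain has dimension $4$ and the submanifold has codimension $2$. The proof adapts resolution by weighted blow-ups to smooth maps satisfying $|\db f|\le C|f|$. As applications, we describe fibers and degeneracy loci of pseudoholomorphic maps and zero sets of closed anti-invariant forms, and we answer a question of Gong and Rosay for smooth maps.
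\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
Two distinct irreducible pseudoholomorphic curves in an almost complex $4$-manifold meet in isolated points, each of which counts positively \cite{Gr, McD, MW}. In complex geometry, every intersection of submanifolds is an analytic set, whatever the dimensions. The structure of such sets rests on the Noetherian property of holomorphic germs. A general almost complex manifold has no non-constant holomorphic functions even locally, and Zhang \cite{Z1} began the study of how much of this structure survives.

We first fix the meaning of a subvariety. In \cite{Z1}, an irreducible subvariety is the image of a somewhere immersed pseudoholomorphic map from a compact connected almost complex manifold. We call these \emph{parametrized} subvarieties. For compact curves there is an equivalent intrinsic description, see \cite{T} and \cite[Section 1]{Z1}. We use its direct extension to all dimensions. All manifolds, maps and almost complex structures are $C^\infty$, and $\mathcal H^e$ denotes Hausdorff measure.

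\begin{definition}\label{subv}
An irreducible $d$-subvariety of $(X,J)$ is the closure $\overline S$ of a connected embedded almost complex submanifold $S$ of complex dimension $d$, such that $\mathcal H^{2d}(S)$ and $\mathcal H^{2d-2}(\overline S\setminus S)$ are locally finite in $X$. For $d=0$ it is a point.
\end{definition}

The following is the intrinsic form of \cite[Question 1.1]{Z1}, with the assumption on the codimension removed.

\begin{question}\label{q}
Let $u:X\to M$ be pseudoholomorphic and let $Z\subset M$ be an almost complex submanifold. Is $u^{-1}(Z)$ a locally finite union of irreducible subvarieties?
\end{question}

The main theorem of \cite{Z1}, Theorem 1.2 there, gives a positive answer when $X$ is compact of real dimension $4$ and $Z$ has real codimension $2$. For larger $X$ and the same codimension, \cite[Theorem 3.8]{Z1} shows that $u^{-1}(Z)$ has finite Hausdorff measure in codimension $2$ and a positive cohomology assignment, but gives no regularity. Compactness is removed in \cite{Z2}. Higher codimension allows excess intersection. The paper \cite{Z3} treats one instance, the singularity subset of a map with $4$-dimensional domain, and notes that its method does not cover the general case. In a related direction, Caniato \cite{Can} proves countable rectifiability in codimension $4$ for singular sets of weakly pseudoholomorphic maps to projective varieties, when $J$ is real analytic or a closedness condition holds.

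We answer Question \ref{q} in all dimensions and codimensions.

\begin{theorem}\label{main}
Let $u:(X,J)\to (M,J_M)$ be a pseudoholomorphic map, and let $Z\subset M$ be an embedded almost complex submanifold which is closed as a subset. Then $A=u^{-1}(Z)$ has a canonical locally finite partition into connected embedded almost complex submanifolds, called strata, with the following properties.
\begin{enumerate}
\item If $S$ is a stratum of complex dimension $d$, then $\mathcal H^{2d}(S)$ and $\mathcal H^{2d-2}(\overline S\setminus S)$ are locally finite, so $\overline S$ is an irreducible $d$-subvariety. Integration over $S$ is a closed current on $X$.
\item If $d$ is the largest complex dimension of a stratum, then $A$ is an almost complex submanifold of that dimension outside a closed set of locally finite $\mathcal H^{2d-2}$-measure.
\item Near each point of $A$ there are $C,\mu>0$ such that $$\dist(q,A)^\mu\le C\dist(u(q),Z).$$
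\end{enumerate}
\end{theorem}

No taming form and no real analyticity are assumed. In codimension $2$ we also obtain pure dimension, multiplicities and the homology class.

\begin{theorem}\label{divisor}
In Theorem \ref{main}, suppose $X$ is connected of real dimension $2n$, $Z$ has real codimension $2$, and $u(X)\nsubseteq Z$. Then the strata of complex dimension $n-1$ are open in $A$, and their union is dense in $A$. They carry integers $m_S\ge1$ such that the Borel--Moore class $\sum m_S[\overline S]$ is Poincar\'e dual to $u^*PD[Z]$.
\end{theorem}

For $n=2$ this is Zhang's theorem, here with a proof that does not use positive cohomology assignments. Taking $u$ to be an inclusion gives the following.

\begin{cor}\label{inter}
The intersection of two compact almost complex submanifolds $Z_1,Z_2$ is a finite union of irreducible subvarieties. If $Z_1$ is connected of real dimension $4$ and $Z_1\nsubseteq Z_2$, it is a finite union of compact $J$-holomorphic curves and points, whatever the codimension of $Z_2$.
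\end{cor}

The proofs use only that $A$ is locally the zero set of a smooth vector-valued map $f$ with $|\db f|\le C|f|$. They therefore give more.

\begin{theorem}\label{sections}
Let $\sigma$ be a smooth section of a complex vector bundle $E\to X$ with a connection, and suppose that $|\nabla^{0,1}\sigma|\le C|\sigma|$ locally. Then Theorem \ref{main} holds for $A=\sigma^{-1}(0)$, with $|\sigma(q)|$ in place of $\dist(u(q),Z)$. If $E$ is a line bundle, $X$ is connected and $\sigma\not\equiv0$, then Theorem \ref{divisor} holds with $c_1(E)$ in place of $u^*PD[Z]$.
\end{theorem}

Here is the idea of the proof. The difficulty is finiteness: small components of $A$ must not accumulate at a point or along another component. We obtain it by resolving the singularities of $f$. The algorithm is the weighted one of Abramovich--Temkin--W{\l}odarczyk \cite{ATW} and McQuillan \cite{McQ}, in a logarithmic form close to Quek's \cite{Que}. From these works and Hironaka's method we take the invariant, maximal contact and coefficient ideals. Resolution is known for quasianalytic classes of smooth functions \cite{BM}, but $f$ and $J$ need not lie in such a class. Moreover, $J$ does not in general lift smoothly to a blow-up, see \cite{Duv, HST}.

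The new part is to find a class which is stable under the algorithm and has unique continuation. In Section \ref{log} we allow $J$ to be smooth only in polar coordinates along the exceptional divisors, as for the b-complex structures of \cite{AJ}, and we prove unique continuation from these divisors. In Section \ref{centers} we show that the inequality for $f$ passes to its weighted derivatives. This turns the formal center of the algorithm into an actual submanifold along which $J$ can be blown up. Section \ref{finite} carries out the blow-up and the induction, and Section \ref{global} deduces the theorems. Section \ref{app} contains applications to pseudoholomorphic maps, closed forms and a problem of Gong and Rosay \cite{GR}.

\subsection{Further directions}
Two refinements are not proved here. For $d\ge2$ we do not show that $\overline S$ is a parametrized subvariety, so \cite[Question 1.1]{Z1} remains open in that stronger reading. Our local parametrizations are smooth only in polar coordinates. We also do not claim that $\overline S\setminus S$ is a union of strata. Such a refinement would relate our result to the $J$-analytic sets of Elkhadhra \cite{Elk}.

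\section{Unique continuation on logarithmic domains}\label{log}
This section introduces the spaces that occur after blowing up, and proves that a solution of our inequality on such a space is not flat unless it is zero.

\subsection{Logarithmic domains}
Let $U\subset\C^k\times\C^l$ be open, with coordinates $(x,y)$, and put $U^\circ=U\cap\{x_1\cdots x_k\ne0\}$. Writing $x_a=r_ae^{i\theta_a}$ with $r_a\ge0$ gives a manifold with corners $\hat U\to U$. The \emph{standard frame} consists of the commuting real vector fields
$$r_a\partial_{r_a},\qquad \partial_{\theta_a},\qquad \partial_{\re y_j},\qquad \partial_{\im y_j}.$$
We say that the last two \emph{belong to} $y_j$. The letter $D$ denotes a field of this frame, and $D^\alpha$ a product of such fields.

A function on $U^\circ$ is \emph{p-smooth} if it extends smoothly to $\hat U$. A tensor is p-smooth if its coefficients in the standard frame are. We write $|\cdot|$ for the Euclidean norm of vectors and covectors, and $|\cdot|_b$ for the norm in which the frame is orthonormal. Thus $|D|$ is $r_a$ or $1$. The symbol $\lesssim$ denotes an inequality on $U^\circ$ up to a constant which is locally uniform on $U$. Two facts follow from Taylor's formula.
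\begin{itemize}
\item[(P1)] If $\phi$ is p-smooth and $|\phi|\lesssim|x^\gamma|$ with $\gamma\in\N^k$, then $\phi/x^\gamma$ is p-smooth.
\item[(P2)] A p-smooth $\phi$ satisfies $|d\phi|\lesssim1$ if and only if $\phi|_{r_a=0}$ is independent of $\theta_a$ for each $a$. We then call $\phi$ \emph{regular}. A regular function is locally Lipschitz on $U$, and its derivatives $D^\alpha\phi$ are regular.
\end{itemize}
For an almost complex structure $J$ we put $\db\phi=\frac12(d\phi+i\,d\phi\circ J)$.

\begin{definition}
A logarithmic domain of dimension $n=k+l$ is such a set $U$ with a p-smooth almost complex structure $J$ on $U^\circ$ satisfying $|\db\log x_a|\lesssim1$ and $|\db y_j|\lesssim1$. A p-smooth map $f=(f_\nu)$ with values in a complex vector space is quasi-holomorphic if $|\db f|\lesssim|f|$.
\end{definition}

For $k=0$ this is just a chart of an almost complex manifold. If $J_0$ is the standard structure, then
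\begin{equation}\label{JJ0}
d\phi\circ(J-J_0)=-2i\,\db\phi\qquad\text{for }\phi=\log x_a,\ y_j.
\end{equation}
So the bounds in the definition say that $|(J-J_0)v|_b\lesssim|v|$. In particular $|Jv|\lesssim|v|$. Evaluating $\db f$ on $r_a\partial_{r_a}$ gives $|\partial_{\theta_a}f|\lesssim r_a$, so quasi-holomorphic maps are regular. We use the following operations.

\smallskip\noindent\emph{Centering.} Near $p\in U$ we regard the $x_a$ with $x_a(p)\neq0$ as $y$-coordinates, and translate so that $p=0$. The fiber of $\hat U$ over $p$ is then a torus. The Taylor series at $p$ of a p-smooth function is a series in $(r,y,\bar y)$ whose coefficients are functions on this torus. The function is \emph{flat} at $p$ if this series is zero. For regular $f$, we write $f^p$ for the smooth germ at $p$ of $f|_{x=0}$. If $p\in U^\circ$, this is the germ of $f$ itself.

\smallskip\noindent\emph{Faces.} Along $r_a=0$, the structure $J$ preserves the plane spanned by $r_a\partial_{r_a}$ and $\partial_{\theta_a}$. The quotient structure along $\{r_a=0,\theta_a=0\}$ makes the face $\{x_a=0\}$ a logarithmic domain. The differential of a regular function annihilates this plane, so on regular functions $\db$ commutes with restriction to the face. In particular, quasi-holomorphic maps restrict to quasi-holomorphic maps.

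\smallskip\noindent\emph{Changes of coordinates.} If $Y=(Y_1,\dots,Y_l)$ is regular, $Y(p)=0$, and $Y^p$ is a local diffeomorphism, we may use $(x,Y)$ as coordinates near $p$. This is a diffeomorphism of $\hat U$ near the torus, and it changes both norms by bounded factors. It preserves all the notions above.

\smallskip\noindent\emph{Pull-back and division.} Let $\pi:\tilde U\to U$ be a polynomial map whose $x$-components are monomials in $\tilde x$, and which is a local diffeomorphism on $\tilde U^\circ$. It is locally Lipschitz, and it pulls back p-smooth functions and $1$-forms to p-smooth ones. By \eqref{JJ0}, $(\tilde U,\pi^*J)$ is a logarithmic domain as soon as the forms $\db\log\tilde x_a$ and $\db\tilde y_j$ are p-smooth and locally bounded. In that case $f\circ\pi$ is quasi-holomorphic if $f$ is. Finally, if $f$ is quasi-holomorphic and $|f|\lesssim|x^\gamma|$, then $f/x^\gamma$ is quasi-holomorphic.

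\subsection{Unique continuation}
We recall two standard results on the unit disk $\mathbb D$, with coordinate $\zeta$. For the first see \cite{NW, IR}. The second is the similarity principle, see \cite[Section 2]{GR}.
\begin{itemize}
\item[(D1)] The $J$-holomorphic disks centered at a point cover a neighborhood of it. Moreover, let $J$ range over a family of structures on the unit ball which is bounded in every $C^m$ norm. There are $c,C>0$ such that for each $J$ and each unit vector $v$ there is a $J$-holomorphic map $\Gamma$ from $\overline{\mathbb D}$ to the ball with $\Gamma(0)=0$, $\|\Gamma\|_{C^2}\le C$ and $|\partial_{\re\zeta}\Gamma-cv|\le c/2$.
\item[(D2)] If $F$ is a vector-valued $C^1$ map on $\overline{\mathbb D}$ with $|\db F|\le\kappa|F|$ and $\kappa$ is small, then $F=\Phi F_0$, where $F_0$ is holomorphic and $\Phi$ is a continuous matrix with $|\Phi-1|\le C\kappa$. Hence $\log|F(0)|$ is at most $C\kappa$ plus the mean of $\log|F|$ on the unit circle. By rescaling, for any $\kappa$, a solution with a zero of infinite order vanishes identically.
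\end{itemize}

\begin{prop}\label{uc}
A quasi-holomorphic map $f$ on a connected logarithmic domain which is flat at one point vanishes identically.
\end{prop}
\begin{proof}
For $k=0$, (D1) and (D2) show that the closed set of points where $f$ is flat is open. In general it therefore suffices to find a nonempty open subset of $U^\circ$ on which $f=0$.

We use induction on $k$, and may assume that $U$ is a polydisk centered at the given point. By induction $f$ vanishes on the face $\{x_1=0\}$. So $f/x_1$ is quasi-holomorphic, and it is again flat at $0$. Repeating this gives $|f|\lesssim|x_1|^m$ for every $m$. Centering at a point of the face where the other $x_a$ are nonzero, we reduce to the case where $k=1$ and $|f|\lesssim|x|^m$ for every $m$.

Fix a small $\epsilon>0$. For $r_0<\epsilon/3$, to be chosen small, put
$$\Omega=\{0<|x|\le r_0,\ |y|\le\epsilon\},\qquad\Omega'=\{0<|x|\le3r_0,\ |y|\le2\epsilon\}.$$
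Let $q=(x_q,y_q)\in\Omega$ and $r=|x_q|$. Use the coordinates $\ell=\log(x/x_q)$ and $(y-y_q)/r$ on their unit ball, which lies in $\Omega'$. By (P1), $(J-J_0)D/|D|$ is p-smooth for each $D$. It follows that in these coordinates $J$ is bounded in every $C^m$ norm and $\db\ell$ is $O(r)$ in $C^1$, uniformly in $q$. Apply (D1) with $v=\partial_{\re\ell}$. The resulting disk $\Gamma$ through $q$ satisfies
$$|\nabla\re(\ell\circ\Gamma)|\ge c/2,\qquad \Delta(\ell\circ\Gamma)=O(r),\qquad\|y\circ\Gamma-y_q\|_{C^2}=O(r).$$
Its Euclidean derivative is $O(r)$, so $|\db(f\circ\Gamma)|\le Cr|f\circ\Gamma|$.

Consider the weight
$$\phi=-(\epsilon^2-|y|^2)\log|x|+|x|^{1/2}.$$
Along $\Gamma$, the Laplacian of the first term is $O(r|\log r|)$. That of the second is at least a constant times $r^{1/2}$, up to an error $O(r^{3/2})$. So for small $r_0$ we have $\Delta(\phi\circ\Gamma)\ge4c'r^{1/2}$ with $c'>0$ independent of $q$. Let $\lambda\ge1$ and $\Psi=\log|f|+\lambda\phi$. By (D2), the mean of $\Psi\circ\Gamma$ on the unit circle is at least $\Psi(q)+c'r^{1/2}-Cr$. If $r_0$ is small, independently of $\lambda$, this exceeds $\Psi(q)$ whenever $f(q)\ne0$.

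Now $\Psi\to-\infty$ as $x\to0$. Unless $f=0$ on $\Omega'$, the function $\Psi$ thus attains a finite maximum on $\Omega'$, and it does so outside $\Omega$. On $\Omega'\setminus\Omega$ we have $\phi\le C_0:=\epsilon^2|\log r_0|+1$. Therefore
$$\log|f|+\lambda\phi\le\sup_{\Omega'}\log|f|+\lambda C_0\qquad\text{on }\Omega'.$$
Letting $\lambda\to\infty$ shows that $f=0$ on $\{\phi>C_0\}$, a set with nonempty interior.
\end{proof}

\section{Weighted centers}\label{centers}
In this section $f$ is quasi-holomorphic on a logarithmic domain of dimension $n$, the coordinates are centered at $p$, and $f(p)=0$. All statements are made near $p$.

\subsection{Weighted derivatives}
Fix $s\le l$ and numbers $1\ge w_1\ge\dots\ge w_s\ge w_*>0$. Give the fields belonging to $y_j$, $j\le s$, the weight $w(D)=w_j$, and give all other fields of the frame the weight $w_*$. Let $w(\alpha)$ be the total weight of $D^\alpha$, and put
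$$\Lambda=\sum_{w(\alpha)<1}|D^\alpha f|^{1/(1-w(\alpha))}.$$
Then $|D^\alpha f|\lesssim\Lambda^{1-w(\alpha)}$ when $w(\alpha)\le1$.

The fields $D$ are the coordinate fields of $(\log r,\theta,\re y,\im y)$. For $q\in U^\circ$ and small $\rho>0$, let $Q(q,\rho)$ be the box in which the coordinate corresponding to $D$ differs from its value at $q$ by at most $\rho^{w(D)}$. We use Taylor's formula in these coordinates, to a degree $m$ with $mw_*\ge1$, so that the remainder is $O(\rho)$. It gives two estimates.
\begin{itemize}
\item[(B1)] If $\Lambda(q)\le\rho$, then $\Lambda\lesssim\rho$ on $Q(q,\rho)$. Indeed, if $w(\alpha)<1$, each term of the expansion of $D^\alpha f$ at $q$ is $O(\rho^{1-w(\alpha)})$.
\item[(B2)] Suppose $|\phi|\lesssim\rho$ on $Q(q,\rho)$, and the derivatives $D^\beta\phi$, $|\beta|\le m+1$, are uniformly bounded there. Then $|D^\alpha\phi(q)|\lesssim\rho^{1-w(\alpha)}$ for $w(\alpha)<1$. Indeed, the Taylor polynomial is $O(\rho)$ on the box, and all norms on polynomials of degree at most $m$ are equivalent.
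\end{itemize}
The next estimate is the key step.

\begin{prop}\label{key}
Suppose $\Lambda(p)=0$ and $|\db y_j|\lesssim\Lambda^{w_j}$ for $j\le s$. Then
$$|\db D^\alpha f|\lesssim\Lambda^{1-w(\alpha)}\qquad\text{whenever }w(\alpha)<1.$$
\end{prop}
\begin{proof}
Fix a field $v$ of the frame, a point $q\in U^\circ$ near $p$, and a small $\rho>\Lambda(q)$. Let $e$ be the value of $|v|$ at $q$. It is comparable to $|v|$ on $Q=Q(q,\rho)$. We have $2\db\phi(v)=L\phi$, where
$$L=v+iJv=v+iJ_0v+i\sum_Dc_DD,$$
and the functions $c_D/|v|$ are p-smooth. We claim that
$$|c_D-c_D(q)|\lesssim e\rho^{w(D)}\qquad\text{on }Q.$$
If $D$ belongs to $y_j$ with $j\le s$, then $|c_D|\lesssim e\rho^{w_j}$ on $Q$, by \eqref{JJ0}, the hypothesis and (B1). Otherwise $w(D)=w_*$, and the claim holds because $Q$ has diameter $O(\rho^{w_*})$.

Let $L_q$ be $L$ with its coefficients frozen at $q$. On $Q$ we have $|Lf|\lesssim e|f|\lesssim e\rho$ and $|Df|\lesssim\rho^{1-w(D)}$. Hence $|L_qf|\lesssim e\rho$ on $Q$. Since $f$ is regular, $(v+iJ_0v)f/|v|$ is p-smooth, so $e^{-1}L_qf$ has uniformly bounded derivatives on $Q$. As $L_q$ commutes with $D^\alpha$, (B2) gives
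$$|LD^\alpha f(q)|=|D^\alpha L_qf(q)|\lesssim e\rho^{1-w(\alpha)}.$$
Let $\rho$ decrease to $\Lambda(q)$. The frame is orthogonal for the Euclidean metric, so the result follows.
\end{proof}

\subsection{The invariant}
Let $F$ be a smooth germ on a manifold of real dimension at most $2n$. A non-increasing sequence $\mathbf v=(v_1,v_2,\dots)$ of non-negative numbers is \emph{admissible} for $F$ if, in some real coordinates $z$ centered at the point, every monomial $z^\beta$ in the Taylor series of $F$ satisfies $\sum v_a\beta_a\ge1$. We pad such sequences with zeros to length $2n$ and order them lexicographically. Given $w_1,\dots,w_s$, we write
$$\bw=(w_1,w_1,\dots,w_s,w_s,0,\dots,0).$$
For $j\le s$, put $w^j(D)=\max(w(D),w_j)$, and extend $w^j$ additively to multi-indices.

\begin{prop}\label{construct}
There are coordinates centered at $p$, an integer $s\ge0$, and rational numbers $1\ge w_1\ge\dots\ge w_s>0$ such that the following hold with $w_*=w_s$.
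\begin{enumerate}
\item[(a)] $\bw$ is admissible for $f^p$ in the coordinates $\re y_1,\im y_1,\re y_2,\dots$.
\item[(b)] $|\db y_j|\lesssim\Lambda^{w_j}$ for $j\le s$.
\item[(c)] For $j\le s$, $y_j$ is a linear combination, with p-smooth coefficients, of the $D^\alpha f_\nu$ with $w^j(\alpha)\le1-w_j$.
\end{enumerate}
The sequences $\bw$ so obtained lie in a set, depending only on $n$, which has no infinite strictly increasing sequence.
\end{prop}

If $s=0$, we put $\Lambda=|f|$ and use only the multi-index $\alpha=0$.

\begin{proof}
Starting from $s=0$, suppose we have $y_1,\dots,y_s$ and weights satisfying (b), (c) and $\Lambda(p)=0$. If (a) holds, we stop. This is the case if $s=l$.

Otherwise, split each multi-index in the Taylor series of $f^p$ as $(\alpha',\alpha'')$, where $\alpha'$ refers to $y_1,\dots,y_s$. Some of those which occur have $w(\alpha')<1$, and these have $\alpha''\neq0$ because $\Lambda(p)=0$. Let
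\begin{equation}\label{next}
w_{s+1}=\max\frac{1-w(\alpha')}{|\alpha''|},
\end{equation}
the maximum being taken over them. It is attained, and $\Lambda(p)=0$ gives $w_{s+1}\le w_s$ (or $w_1\le1$ if $s=0$). Redefine $\Lambda$ using $w_*=w_{s+1}$. The new $\Lambda$ dominates the old one up to a constant, so (b) persists. It still vanishes at $p$, by \eqref{next} and because derivatives of $f$ involving $r_a\partial_{r_a}$ or $\partial_{\theta_a}$ vanish on $x=0$. Thus Proposition \ref{key} applies.

Take a multi-index attaining the maximum and remove one factor $D$ from its part $\alpha''$. We obtain a regular function $\eta=D^\alpha f_\nu$ with
$$w(\alpha)=1-w_{s+1},\qquad\eta(p)=0,\qquad D\eta(p)\ne0,\qquad|\db\eta|\lesssim\Lambda^{w_{s+1}}.$$
On the almost complex manifold $\{x=0\}$, the differentials of $y_1,\dots,y_s,\eta$ at $p$ are complex linear. They are independent over $\C$, because $D$ annihilates $y_1,\dots,y_s$ and not $\eta$. So these functions define a submersion to $\C^{s+1}$, and we can change coordinates so that $y_{s+1}=\eta$ while $y_1,\dots,y_s$ are kept.

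Under this change, each old field of the frame is a p-smooth combination of new fields of no greater weight, and conversely. This holds for $w$ and for each $w^j$. Hence $\Lambda$ changes by a bounded factor, and (b) and (c) hold for $j\le s+1$. This completes the inductive step.

Finally, for fixed $w_1,\dots,w_s$, the numerator in \eqref{next} takes finitely many values. So the possible next entries, together with $0$, contain no infinite strictly increasing sequence. The last assertion follows entry by entry.
\end{proof}

We keep these coordinates and weights. The next lemma shows that $\bw$ is intrinsic. We state it in a form that also applies after blowing up.

\begin{lemma}\label{compare}
Let $\tilde f$ and $\eta_1,\dots,\eta_s$ be regular near a point $\tilde p$ of a logarithmic domain of dimension $n$. Let $W_D$ be real p-smooth vector fields there, indexed by the fields $D$ above, and let $W^\alpha$ denote their products in any order. Assume:
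\begin{enumerate}
\item[(i)] $W_D\eta_h$ is a p-smooth multiple of $\eta_h$ unless $D$ belongs to $y_h$;
\item[(ii)] $\eta_j$ is a p-smooth combination of the $W^\alpha\tilde f_\nu$ with $w^j(\alpha)\le1-w_j$;
\item[(iii)] those $\eta_j$ which vanish at $\tilde p$ are distinct $y$-coordinates at $\tilde p$.
\end{enumerate}
Then every sequence admissible for $\tilde f^{\tilde p}$ is at least $\bw$. If $\bw$ is admissible, then all $\eta_j$ vanish at $\tilde p$. In that case, in coordinates centered at $\tilde p$, the restriction of $W^\alpha\tilde f$ to $\{\tilde r=0,\ \eta=0\}$ is flat at $\tilde p$ whenever $w(\alpha)<1$.
\end{lemma}
\begin{proof}
Let $\mathbf v\le\bw$ be admissible in coordinates $z$. All p-smooth vector fields are tangent to $\{\tilde r=0\}$, and we work on this set, with coordinates $(\tilde\theta,z)$. Define the order of a function to be the infimum of the $\mathbf v$-weights of the monomials in its Taylor series in $z$, with $\tilde\theta$ as a parameter. Thus $\tilde f$ has order at least $1$.

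We show by induction on $j$ that $v_{2j-1}=v_{2j}=w_j$, and that we may take $z_{2j-1}+iz_{2j}=\eta_j$. Assume this for all smaller indices. Then $v_a\le w_j$ for $a\ge2j-1$. By (i), $W_D$ lowers the order by at most $w^j(D)$. By (ii), $\eta_j$ has order at least $w_j$. So $\eta_j(\tilde p)=0$, and the linear part of $\eta_j$ involves only those $z_a$ with $v_a\ge w_j$. By (iii), two coordinates $z_a$ with $a\ge2j-1$ have weight $w_j$ and can be replaced by $\re\eta_j$ and $\im\eta_j$. This replacement does not change the order. Indeed, the new filtration of power series is contained in the old one, and the two have the same dimensions modulo each power of the maximal ideal. After a permutation, the inductive step is complete.

It follows that $\mathbf v=\bw$. Now $W_D$ lowers the order by at most $w(D)$. So $W^\alpha\tilde f$ has positive order when $w(\alpha)<1$, which is the last assertion.
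\end{proof}

Taking $\tilde f=f$, $\eta_j=y_j$ and $W_D=D$, we see that $\bw$ is the least admissible sequence for $f^p$. We denote it by $\inv(f,p)$. At points of $U^\circ$ it is invariant under diffeomorphisms, and it depends only on the ideal generated by the real and imaginary parts of the $f_\nu$. We put
$$S_\bw(f)=\{q\in U^\circ: f(q)=0,\ \inv(f,q)=\bw\}.$$

\subsection{Restriction to the center}
Write $y=(y',y'')$ with $y'=(y_1,\dots,y_s)$, and let $H=\{y'=0\}$. Choose a positive integer $N$ such that all $Nw_j$ and all $N/(1-w(\alpha))$ with $w(\alpha)<1$ are integers. Take $N=1$ if $s=0$. Define
$$G=\big((D^\alpha f_\nu)^{N/(1-w(\alpha))}\big)_{\nu,\ w(\alpha)<1},\qquad g=G|_H.$$
The map $g$ plays the role of the coefficient ideal, and $|G|$ is comparable to $\Lambda^N$. By (a), $g^p$ is flat. Applying (B1) at the projection of a point to $H$ gives
\begin{equation}\label{Lambda}
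\Lambda\lesssim\sum_{j\le s}|y_j|^{1/w_j}+|g(x,y'')|^{1/N}.
\end{equation}
The submanifold $H$ need not be $J$-invariant, but the error is small enough for the following.

\begin{prop}\label{restrict}
There is a structure $J_H$ which makes $H$ a logarithmic domain on which $g$ is quasi-holomorphic.
\end{prop}
\begin{proof}
We may assume $s\ge1$. Proposition \ref{key} and the chain rule give
$$|\db G|\lesssim\Lambda^N,\qquad|DG|\lesssim\Lambda^{N-w(D)}.$$
Let $P$ be the coordinate projection onto $TH$, and put $J'=PJ$ on $TH$. By \eqref{JJ0} and (b), for $v\in TH$ the $y_j$-component of $Jv-J'v$ is $O(\Lambda^{w_j}|v|)$. Therefore $J'^2=-(1+R)$, where $R=PJ(1-P)J$ satisfies $|Rv|_b\lesssim\Lambda^{w_s}|v|$. Since $\Lambda(p)=0$, we may define
$$J_H=J'(1+R)^{-1/2}$$
near $p$ by the binomial series. It is p-smooth, and $J_H^2=-1$ because $R$ commutes with $J'$. Also $|(J_H-J')v|_b\lesssim\Lambda^{w_s}|v|$. So $(H,J_H)$ is a logarithmic domain, and the $D$-component of $J_Hv-Jv$ is $O(\Lambda^{w(D)}|v|)$ for every $D$. Consequently
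$$|\db_{J_H}g(v)|\le|\db G(v)|+|dG(J_Hv-Jv)|\lesssim\Lambda^N|v|\lesssim|g||v|.\qedhere$$
\end{proof}

\begin{cor}\label{strata}
If $g\equiv0$, then $S_\bw(f)=H^\circ$ near $p$. Every nonempty set $S_\bw(f)$ is an embedded almost complex submanifold of $U^\circ$ of complex dimension $n-s$.
\end{cor}
\begin{proof}
If $g\equiv0$, then $D^\alpha f=0$ on $H$ for $w(\alpha)<1$. So $\bw$ is admissible at every point of $H^\circ$. Lemma \ref{compare}, applied at nearby points with $\eta_j=y_j$ and $W_D=D$, shows that it is the least admissible sequence there, and that it is not admissible off $H$. By (b), the forms $dy_j$, $j\le s$, are complex linear along $H^\circ$, so $H^\circ$ is almost complex.

If $p\in U^\circ$, then $g=g^p$ is flat at $p$. Hence $g\equiv0$ by Propositions \ref{restrict} and \ref{uc}. This proves the second statement.
\end{proof}

\section{Local finiteness}\label{finite}
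We keep the notation of Section \ref{centers}, and take $U$ to be a small polydisk centered at $p=0$.

\subsection{Monomial charts}
Suppose $g\not\equiv0$. By Propositions \ref{restrict} and \ref{uc}, its Taylor series $\sum_\beta r^\beta g_\beta(\theta,y'')$ at $p$ is nonzero. Let $B\subset\N^k$ be the set of minimal elements, for the componentwise order, among the $\beta$ with $g_\beta\ne0$. This set is finite. Also $0\notin B$ because $g^p$ is flat, so $k\ge1$. Put
$$\psi(\xi)=\min_{\beta\in B}\langle\beta,\xi\rangle,\qquad\xi\in\R^k_{\ge0}.$$
Subdivide $\R^k_{\ge0}$ into finitely many rational simplicial cones on which $\psi$ is linear. For such a cone, with integral generators $m^1,\dots,m^k$, define $\kappa(\tilde x,y'')=(\tilde x^m,y'')$, where $(\tilde x^m)_b=\prod_a\tilde x_a^{m^a_b}$. Put $\gamma_a=\psi(m^a)$.

\begin{lemma}\label{monomial}
On $\kappa^{-1}(H)$ we have $g\circ\kappa=\tilde x^\gamma\tilde g$, where $\tilde g$ is regular and $\tilde g^{\tilde p}$ is not flat for any $\tilde p$. Moreover $|g|\lesssim\max_{\beta\in B}|x^\beta|$ near $p$.
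\end{lemma}
\begin{proof}
Each $\log\tilde x_a$ is a constant linear combination of the $\log x_b$, so $\kappa^{-1}(H)$ is a logarithmic domain. It is star-shaped about the origin, so its faces are connected. In the Taylor series of $g\circ\kappa$ at the origin, $r^\beta$ becomes the monomial in $\tilde r$ with exponents $\langle\beta,m^a\rangle$. Distinct $\beta$ give distinct exponents, and all which occur are at least $\gamma$. One of them equals $\gamma$, since $\psi$ is linear on the cone.

If the Taylor series of a quasi-holomorphic map at the origin is divisible by $\tilde r_a$, then the map vanishes on the face $\{\tilde x_a=0\}$ by Proposition \ref{uc}. It can then be divided by $\tilde x_a$. Repeating this gives $g\circ\kappa=\tilde x^\gamma\tilde g$, with $\tilde g$ quasi-holomorphic and not identically zero on $\{\tilde x=0\}$. For each set $I$ of indices, the locus where $\tilde x_a=0$ exactly for $a\in I$ is a connected almost complex manifold whose closure contains $\{\tilde x=0\}$. So $\tilde g$ is not identically zero on it, and by Proposition \ref{uc} its restriction is nowhere flat.

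Finally, if $(-\log|x_a|)_a$ lies in the cone, then $x=\tilde x^m$ with all $|\tilde x_a|\le1$, and $|\tilde x^\gamma|=\max_{\beta\in B}|x^\beta|$. The bound follows because $\tilde g$ is bounded on compact sets.
\end{proof}

\subsection{The weighted blow-up}
\begin{prop}\label{blowup}
There are finitely many maps $\pi:\tilde U\to U$ from logarithmic domains of dimension $n$, each with a compact set $K\subset\pi^{-1}(p)$ and a monomial $t$ in $\tilde x$, such that the following hold.
\begin{enumerate}
\item $\pi$ is locally Lipschitz and restricts to a local diffeomorphism $\tilde U^\circ\to U^\circ$. Also $f\circ\pi=t\tilde f$ with $\tilde f$ quasi-holomorphic.
\item At each $\tilde p\in K$, either $\tilde f(\tilde p)\ne0$ or $\inv(\tilde f,\tilde p)>\inv(f,p)$.
\item For any neighborhoods $\mathcal N$ of the sets $K$, the images $\pi(\mathcal N\cap\tilde U^\circ)$ cover all points of $U^\circ$ near $p$, except those of $H$ when $g\equiv0$.
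\end{enumerate}
\end{prop}
\begin{proof}
\emph{The charts.} If $g\equiv0$, put $\psi=+\infty$. We use the following data.
\begin{itemize}
\item Type $0$, present only if $g\not\equiv0$: a cone as in Lemma \ref{monomial}, with generators $m^1,\dots,m^k$, and $\tau_a=\psi(m^a)/N$.
\item Type $j$, for $1\le j\le s$: a cone with generators $(m^a,\tau_a)$, $1\le a\le k+1$, from a fixed rational simplicial subdivision of
$$\mathcal C=\{(\xi,\tau)\in\R^k_{\ge0}\times\R_{\ge0}:N\tau\le\psi(\xi)\}.$$
\end{itemize}
Scale the generators so that they are integral and all $\tau_a$ lie in $N\N$. Put $t=\tilde x^\tau$, and $t^c=\tilde x^{c\tau}$ for $c\in\frac1N\mathbb Z$. Define $\pi$ by
$$x=\tilde x^m,\qquad y_h=t^{w_h}\tilde y_h\quad(h\le s),\qquad y''=y''.$$
In type $j$, the symbol $\tilde y_j$ denotes the constant $1$ and is not a coordinate. Let $\tilde U=\pi^{-1}(U)$ and $K=\pi^{-1}(0)\cap\{|\tilde x_a|\le1,\ |\tilde y_h|\le1\}$. The generators are linearly independent, so $\pi$ is a local diffeomorphism on $\tilde U^\circ$.

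\smallskip\noindent\emph{Proof of} (3). For $q=(x,y)\in U^\circ$ near $0$, put $\xi=(-\log|x_a|)_a$ and
$$T=\max\big(e^{-\psi(\xi)/N},\ |y_1|^{1/w_1},\dots,|y_s|^{1/w_s}\big).$$
Then $T>0$ outside the excluded set. If the first entry is the largest, choose a cone of type $0$ containing $\xi$ and solve $\tilde x^m=x$. If the entry with $y_j$ is the largest, then $(\xi,-\log T)\in\mathcal C$. Choose a cone of type $j$ containing it and solve $\tilde x^m=x$, $t^{w_j}=y_j$. In both cases $|t|=T$, and $q$ has a preimage in $\tilde U^\circ$ with $|\tilde x_a|\le1$ and $|\tilde y_h|\le1$. As $q\to0$, these preimages accumulate only on the sets $K$.

\smallskip\noindent\emph{Proof of} (1). We have $\langle\beta,m^a\rangle\ge N\tau_a$ for $\beta\in B$. So \eqref{Lambda} and Lemma \ref{monomial} give
$$\Lambda\circ\pi\lesssim|t|.$$
By (b) and (P1), the forms $\omega_h=t^{-w_h}\pi^*\db y_h$, $h\le s$, are p-smooth and locally bounded. Each $\log\tilde x_a$ is a constant linear combination of the $\log x_b$ and, in type $j$, of $\log y_j$. In type $j$ we have $\db\log y_j=\omega_j$. Hence $\db\log\tilde x_a$ is p-smooth and locally bounded. So are $\db y''$ and
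$$\db\tilde y_h=\omega_h-w_h\tilde y_h\,\db\log t.$$
Thus $(\tilde U,\pi^*J)$ is a logarithmic domain. Since $|f|\lesssim\Lambda$, the map $\tilde f=t^{-1}f\circ\pi$ is quasi-holomorphic.

\smallskip\noindent\emph{Proof of} (2). We apply Lemma \ref{compare} with $\eta_h=\tilde y_h$. Let $W_D$ be $|t|^{w(D)}$ times the lift of $D$ to $\tilde U^\circ$. The functions $W_D\log x_b$ and $W_Dy''$ are p-smooth. So is $|t|^{w(D)}t^{-w_h}Dy_h$, because it vanishes unless $D$ belongs to $y_h$, in which case $w(D)=w_h$. It follows as above that $W_D\log\tilde x_a$ is p-smooth. Moreover
$$W_D\tilde y_h=|t|^{w(D)}t^{-w_h}Dy_h-w_h\tilde y_h\,W_D\log t.$$
Hence $W_D$ is p-smooth and (i) holds. Condition (iii) is clear.

Put $\phi_\alpha=|t|^{w(\alpha)}t^{-1}(D^\alpha f)\circ\pi$. If $D^{\alpha^+}=DD^\alpha$, then $W_D\phi_\alpha-\phi_{\alpha^+}$ is a p-smooth multiple of $\phi_\alpha$. By induction, $\phi_\alpha$ is a p-smooth combination of the $W^\beta\tilde f$ with $\beta\le\alpha$. If $w^j(\alpha)\le1-w_j$, then $t^{1-w_j}|t|^{-w(\alpha)}$ is p-smooth, so $t^{-w_j}(D^\alpha f)\circ\pi$ is a p-smooth multiple of $\phi_\alpha$. Thus (c) gives (ii).

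Suppose $\tilde f(\tilde p)=0$. The lemma gives $\inv(\tilde f,\tilde p)\ge\bw$. Assume equality. Then all $\tilde y_h$ vanish at $\tilde p$, so the chart has type $0$. Furthermore, in coordinates centered at $\tilde p$, each $\phi_\alpha$ with $w(\alpha)<1$ has flat restriction to $\{\tilde r=0,\ \tilde y'=0\}$. On $\{\tilde y'=0\}$ we have $\pi=\kappa$ and $t^N=\tilde x^\gamma$. The components of $\tilde g$ are therefore positive powers of the components of these $\phi_\alpha$, up to p-smooth factors of modulus $1$. So $\tilde g^{\tilde p}$ is flat, contrary to Lemma \ref{monomial}.
\end{proof}

\subsection{The induction}
A \emph{piece} for $f$ consists of a polydisk $V\subset\C^{k'}\times\C^{l'}$ centered at $0$, a compact set $L\subset V$, and a locally Lipschitz map $\varphi:V\to U$ which restricts to a local diffeomorphism from $V^\circ$ to one of the manifolds $S_\bw(f)$.

\begin{theorem}\label{local}
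Let $f$ be quasi-holomorphic on a logarithmic domain $U$, and let $p\in U$.
\begin{enumerate}
\item There are finitely many pieces such that the sets $\varphi(L\cap V^\circ)$ cover $f^{-1}(0)\cap U^\circ$ near $p$.
\item If $f(p)=0$, there is $\mu>0$ with $\dist(\cdot,f^{-1}(0))^\mu\lesssim|f|$ near $p$.
\end{enumerate}
\end{theorem}
\begin{proof}
There is nothing to prove if $f(p)\ne0$. By the last assertion of Proposition \ref{construct}, we may assume the theorem for all data of dimension $n$ whose invariant exceeds $\inv(f,p)$. By Proposition \ref{blowup}(2), it then holds for $\tilde f$ at every point of every $K$. Cover each $K$ by finitely many of the resulting neighborhoods.

On $\tilde U^\circ$, the map $\pi$ is a local diffeomorphism and $t\ne0$. So $\pi$ preserves the zero set and the invariant there, and composition with $\pi$ takes pieces for $\tilde f$ to pieces for $f$. If $g\equiv0$, add the inclusion of $H$, with a compact neighborhood of $p$ in $H$. This is a piece by Corollary \ref{strata}. Now (1) follows from Proposition \ref{blowup}(3).

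By continuity, it suffices to prove (2) at points $q\in U^\circ$ with $f(q)\neq0$. Such a point is $\pi(\tilde q)$, with $\tilde q$ in one of our neighborhoods of a point $\tilde p\in K$, and $|f(q)|=|t(\tilde q)||\tilde f(\tilde q)|$. Let $\delta=\dist(q,f^{-1}(0))$. The map $\pi$ is Lipschitz near $\tilde p$, and it sends the zeros of $t$ and of $\tilde f$ to zeros of $f$. So each factor $\tilde x_a$ of $t$ is either bounded below near $\tilde p$ or satisfies $|\tilde x_a(\tilde q)|\gtrsim\delta$. By the inductive hypothesis, $|\tilde f(\tilde q)|$ is bounded below by a constant times a power of $\delta$. This proves (2).
\end{proof}

\section{The intersection subvariety}\label{global}
We now return to an ordinary almost complex manifold $(X,J)$ of complex dimension $n$, and prove the results of the introduction.

\subsection{The strata}
\begin{proof}[Proof of Theorem \ref{main}]
Locally, $Z$ is the zero set of a submersion $\chi$ to $\C^c$. The differential $d\chi$ identifies the normal bundle of $Z$, which is a complex bundle, with a trivial real bundle. After multiplying $\chi$ by a smooth invertible real matrix, we may assume that $d\chi$ is complex linear along $Z$. Then $\db\chi$ vanishes on $Z$, so $|\db\chi|\lesssim|\chi|$. Since $u$ is pseudoholomorphic, $f=\chi\circ u$ is quasi-holomorphic in a chart of $X$, with zero set $A$.

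Two choices of $\chi$ generate the same real ideal, so $\inv(f,\cdot)$ is a well-defined function on $A$. We define the strata to be the connected components of its level sets. They are embedded almost complex submanifolds by Corollary \ref{strata}.

Let $p\in X$, and let $\mathcal N$ be an open neighborhood on which Theorem \ref{local}(1) holds. Each $V^\circ$ is connected, so it is mapped into a single stratum. Hence only finitely many strata meet $\mathcal N$.

Let $S$ be a stratum of complex dimension $d$. Then $S\cap\mathcal N$ is covered by the sets $\varphi(L\cap V^\circ)$ of those pieces which map $V^\circ$ into $S$. For these pieces $\dim_\C V=d$ and $\varphi$ is Lipschitz on $L$, so $\mathcal H^{2d}(S\cap\mathcal N)<\infty$. By compactness of $L$,
$$(\overline S\setminus S)\cap\mathcal N\subset\bigcup\varphi(L\setminus V^\circ).$$
Each $L\setminus V^\circ$ is a compact subset of finitely many complex hyperplanes. So the left side has finite $\mathcal H^{2d-2}$-measure, and it is empty if $d=0$.

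Integration over $S$, with its complex orientation, is thus a locally rectifiable current. For $d\ge1$, its boundary is a locally flat current of dimension $2d-1$ supported in the closed set $\overline S\setminus S$. A locally flat $e$-current whose support has zero $\mathcal H^e$-measure vanishes \cite[4.1.20]{Fed}. This proves (1).

For (2), remove from $A$ the frontiers of the strata of dimension $d$ and the closures of the strata of smaller dimension. The removed set is closed and has locally finite $\mathcal H^{2d-2}$-measure. A remaining point lies in the closure of only one stratum, so $A$ agrees with that stratum nearby. Statement (3) is Theorem \ref{local}(2), since $|\chi|$ is comparable to $\dist(\cdot,Z)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{inter}]
Apply Theorem \ref{main} with $X=Z_1$. There are finitely many strata by compactness. By Proposition \ref{uc}, the set of points where $f$ is flat is open and closed. So if $X$ is connected and $A\ne X$, no stratum is open in $X$. In real dimension $4$, the closures of the strata are then points and compact irreducible $1$-subvarieties.
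\end{proof}

\subsection{Codimension two and the homology class}
\begin{proof}[Proof of Theorem \ref{divisor}]
Now $f$ is scalar, and as just noted it is nowhere flat. Let $p\in A$, and let $P$ be the leading term of $f$ at $p$, of degree $m$. In coordinates with $J(p)=J_0$ we have $\db_{J_0}f=O(|y|^m)$. So $P$ is a holomorphic polynomial on $T_pX$.

Choose a complex line on which $P\not\equiv0$. On the boundary of a small disk about $p$ in this line, $f$ has winding number $m\ge1$. Hence all nearby parallel disks meet $A$. So the projection of $A$ along the line contains an open subset of $\C^{n-1}$, and $A$ has positive $\mathcal H^{2n-2}$-measure in every neighborhood of $p$. It follows that the strata of dimension $n-1$ are dense in $A$.

Suppose $p$ lies in such a stratum $S$. Then $s=1$, $w_1=1/m$ and $S=\{y_1=0\}$ near $p$, and $f$ vanishes to order $m$ along $S$. So $P$ depends only on the complex linear form $dy_1$, and
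$$f=cy_1^m+O(|y||y_1|^m),\qquad c\ne0.$$
Thus $A=S$ near $p$, and $f$ has degree $m_S=m$ on a small positively oriented normal disk.

The complement $\Sigma\subset A$ of these strata is closed and has locally finite $\mathcal H^{2n-4}$-measure. Its topological dimension is therefore at most $2n-4$. Alexander duality and the exact sequence of Borel--Moore homology give
$$H^2(X,X\setminus A;\mathbb Z)\cong H^{BM}_{2n-2}(A)\cong H^{BM}_{2n-2}(A\setminus\Sigma)=\prod_S\mathbb Z[S].$$
The same argument defines the class $[\overline S]$. The pull-back by $u$ of the Thom class of $Z$ lies in the first group. Its coefficient on $[S]$ is its value on a normal disk, which is $m_S$. Its image in $H^2(X;\mathbb Z)$ is $u^*PD[Z]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sections}]
In a local frame of $E$, the coefficients of $\sigma$ form a quasi-holomorphic map $f$. The ideal they generate does not depend on the frame. The proofs above now apply, with the Thom class of $E$ in place of that of $Z$.
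\end{proof}

\section{Pseudoholomorphic maps and zero sets}\label{app}
The first application extends the descriptions of fibers and singularity subsets in \cite{Z1, Z3}, where the domain has real dimension $4$.

\begin{cor}
Let $u,u':X\to M$ be pseudoholomorphic. Each fiber of $u$, the coincidence set $\{u=u'\}$, and each degeneracy locus $\{\operatorname{rank}_\C du\le e\}$ has a partition satisfying Theorem \ref{main}(1) and (2). If $X$ is compact, each is a finite union of irreducible subvarieties.
\end{cor}
\begin{proof}
For the first two sets, take $Z$ to be a point of $M$ or the diagonal of $M\times M$.

For the third, give $X$ and $M$ almost Hermitian metrics and their Chern connections. These preserve the almost complex structures, and their torsions have no $(1,1)$-part. If $v$ has type $(0,1)$ and $v'$ has type $(1,0)$, then
$$(\nabla_vdu)(v')-(\nabla_{v'}du)(v)=T_M(du\,v,du\,v')-du\,T_X(v,v')=0.$$
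The two terms on the left have types $(1,0)$ and $(0,1)$, so both vanish. Thus $\nabla^{0,1}du=0$ as a section of $\operatorname{Hom}_\C(TX,u^*TM)$. The same holds for its exterior power $\bigwedge^{e+1}_\C du$, and Theorem \ref{sections} applies.
\end{proof}

Bonthrone and Zhang \cite{BZ} proved that the zero set of a nontrivial closed $J$-anti-invariant $2$-form on a closed connected $4$-manifold is a $J$-holomorphic curve. For closed real parts of $(n,0)$-forms in higher dimensions, they obtained finite Hausdorff measure and a positive cohomology assignment \cite[Theorem 4.1]{BZ}. We obtain the subvariety, in the sense of Definition \ref{subv}.

\begin{cor}
Let $\phi$ be an $(e,0)$-form with $e\ge2$ whose real part is closed. Then Theorem \ref{sections} applies to $\phi$. In particular, it applies to closed $J$-anti-invariant $2$-forms in any dimension. If $e=n$, $X$ is connected and $\phi\not\equiv0$, the zero set supports a positive sum of irreducible $(n-1)$-subvarieties dual to the canonical class.
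\end{cor}
\begin{proof}
Write $\phi=\sum\phi_I\vartheta^I$ in a local $(1,0)$-coframe. Since $e\ge2$, the forms $d\bar\phi_I\wedge\bar\vartheta^I$ have no $(e,1)$-component. So the $(e,1)$-component of $d(\phi+\bar\phi)=0$ reads $\sum\db\phi_I\wedge\vartheta^I=O(|\phi|)$. Hence $|\db\phi_I|\lesssim|\phi|$ for each $I$.
\end{proof}

Theorem \ref{sections} has content even when $J$ is integrable. Gong and Rosay \cite{GR} proved that a continuous scalar function with $|\db f|\le C|f|$ has an analytic zero set, and asked whether this holds for vector-valued maps \cite[Problem A(1)]{GR}. As they recall, Pali had treated smooth linear systems under a finite resolution hypothesis. We settle the question for smooth maps. The merely continuous case is not covered.

\begin{cor}
Let $\Omega\subset\C^n$ be open, and let $f:\Omega\to\C^c$ be a $C^\infty$ map with $|\db f|\le C|f|$. Then $f^{-1}(0)$ is a complex analytic set.
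\end{cor}
\begin{proof}
Each stratum $S$ is a complex submanifold, closed in the complement of $\overline S\setminus S$. If it has dimension $d\ge1$, then $\mathcal H^{2d-1}(\overline S\setminus S)=0$. By Shiffman's theorem \cite{Shi}, the closure of an analytic set of pure dimension $d$ across a closed set of zero $\mathcal H^{2d-1}$-measure is analytic. So $f^{-1}(0)$ is a locally finite union of analytic sets.
\end{proof}

\end{document}
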